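# Shortest Sub-Riemannian Curves Can Be Singular on a Cantor Set of Positive Measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper contributes to two subjects.

**Regularity of geodesics.** Sussmann proved that a length minimizer of a real-analytic sub-Riemannian structure is analytic on an open dense set of times. This left open whether the remaining set must be finite, countable, or at least null. We show that it need be none of these. One fixed Carnot group contains minimizers whose singular set is a Cantor set, filling as large a proportion of their length as one wishes.

**Programming with polynomial differential equations.** Bournez, Graça and Pouly showed that the cost of a computation by a polynomial differential equation is the length of its trajectory, and not its duration. We use this idea to pack infinitely many computations of polynomial length into a single curve. We then prove that no competitor can save length by skipping one of them or by running it incorrectly.

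## 1 Introduction

### 1.1 Regularity of Shortest Curves

In a sub-Riemannian manifold, only curves tangent to a given distribution are admissible. Montgomery [Mon94] discovered that a shortest admissible curve need not solve the Hamiltonian geodesic equation. The usual proof of smoothness is therefore unavailable, and the regularity of minimizers has become a central problem of the field [Agr14].

For real-analytic structures, Sussmann [Sus14] proved that every minimizer parametrized by arc length is analytic on an open dense set. An open dense set can have very small measure, as he had already pointed out about a parallel theorem in control theory [Sus86]. Non-smooth minimizers are now known to exist [CJM+25, RSS], but in these examples smoothness fails at an isolated point.

How large can the singular set be? We show that it can occupy nearly the whole curve.

### 1.2 Polynomial Differential Equations as Programs

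The duration of a computation by a polynomial differential equation has no intrinsic meaning, because a change of clock compresses it into an arbitrarily short interval. The length of the trajectory survives any change of clock. Bournez, Graça and Pouly [BGP17] made this their measure of complexity, and proved that polynomial length corresponds to polynomial time.

We turn their idea into a construction. Since time is free, we run a separate computation in each gap of a Cantor set. Each computation certifies that its gap is centred at a rational number and has the right size. Its variables, and hence its length on the bulk of the gap, are polynomial in the inverse of that size. One fixed power of the distance to the Cantor set therefore shrinks all the computations into a curve of finite length.

It remains to make this curve a shortest one. Skipping a computation saves some length, and cheating on a computation costs some. We design the program so that the cost always exceeds the saving.

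## 2 Results and discussion

### 2.1 Our results

Let $\gamma:[0,L]\to\mathbb R^D$ be Lipschitz, with $\gamma(0)=0$. Its *iterated integrals of order $m$* are the numbers
$$\int_{0<\sigma_1<\dots<\sigma_m<L}d\gamma^{i_1}(\sigma_1)\cdots d\gamma^{i_m}(\sigma_m).$$

**Definition 2.1 (Shortest curves).** The curve $\gamma$ is *$S$-shortest* if:

- $|\dot\gamma|=1$ almost everywhere; ▶ *$\gamma$ has length $L$*
- every Lipschitz curve with the same iterated integrals of order at most $S$ has Euclidean length at least $L$. ▶ *no competitor is shorter*

Its *singular set* consists of the times that have no neighbourhood on which $\gamma$ is $C^\infty$.

Horizontal curves from the identity in the free Carnot group of rank $D$ and step $S$ correspond to Lipschitz curves in $\mathbb R^D$, with the same length. Two of them end at the same point exactly when their iterated integrals agree up to order $S$ [FV10, Chapter 7]. So the $S$-shortest curves are precisely the length minimizers of this real-analytic sub-Riemannian manifold.

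**Theorem 2.2 (Large singular sets).** *There are integers $D$ and $S$ such that, for every $\alpha<1$, there is an $S$-shortest curve $\gamma:[0,L]\to\mathbb R^D$ with the following properties.*

1. *The singular set of $\gamma$ is a Cantor set of Lebesgue measure greater than $\alpha L$.*
2. *The curve $\gamma$ is $C^2$, and it is analytic outside its singular set.*
3. *Every $S$-shortest curve with the same iterated integrals of order at most $S$ has a singular set of measure greater than $\alpha L$.*

The curve is explicit. Theorem 5.1 gives a more precise statement.

### 2.2 Applications to optimal control

Minimizers in a Carnot group are the time-optimal trajectories of a polynomial control system whose control lies in a Euclidean ball. Theorem 2.2 thus provides one such system, and pairs of states, for which *every* time-optimal control is non-smooth on a set of times of almost full measure.

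The rank and the step are very large, and we do not try to reduce them. Our result does not address rank two, single-input systems, or the question of whether all minimizers are $C^1$.

### 2.3 Related work

Minimizers have no corners [HL16]. For analytic structures in dimension three, they are analytic outside finitely many points [BFPR22]. Chitour, Jean, Monti, Rifford, Sacchelli, Sigalotti and Socionovo [CJM+25] found the first non-smooth minimizer, which is singular at an endpoint. Rossi, Schiavoni Piazza and Socionovo [RSS] obtained interior singular points and branching, also in Carnot groups. These are the closest results to ours. We know of no earlier minimizer of an analytic structure with infinitely many singular points.

Several ingredients are borrowed.

- Enforcing $P=0$ through the integral of $|P|^2\,dt$ goes back to [Mon94] and to Liu and Sussmann [LS95], whose argument we adapt in Lemma 5.2. It is applied to a singular algebraic curve in [CJM+25].
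- Hakavuori [Hak21] realized trajectories of polynomial differential equations as abnormal curves in Carnot groups. Abnormality alone does not give minimality.
- Gluing bumps that solve one algebraic differential equation is the method of Rubel [Rub81].
- Detecting integers with a periodic function is a classical device [Ric68], and taking monomials as coordinates is Carleman's linearization.

From [BGP17] we take the principle described in Section 1.2. None of its theorems is needed as a black box. The new points are the program itself, the way its amplitude is fixed, and its robustness (Theorem 4.5).

### 2.4 Organization of the remainder of the paper

Section 3 constructs the Cantor set. Section 4 describes the program and states that it is robust. Section 5 deduces Theorem 2.2. The proof of robustness, which is the most technical part, is deferred to Section 6. The appendix lists the notation.

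## 3 Some preliminary results

Fix an even integer $N\ge 8$, to be taken large in Section 6, and put $k=N^2$. Fix also an integer $K\ge4$. Unless stated otherwise, constants depend only on $N$ and $K$.

### 3.1 Iterated integrals

Consider a function of $\sigma$ attached to a curve $\gamma$. We say that it has *order at most $m$* if it is a linear combination, with coefficients independent of $\gamma$, of $1$ and of iterated integrals of $\gamma|_{[0,\sigma]}$ of order at most $m$.

**Lemma 3.1 (Closure properties).** *If $F$ and $G$ have orders at most $m$ and $m'$, then $FG$ has order at most $m+m'$, and $\int_0^\sigma F\,d\gamma^i$ has order at most $m+1$.*

*Proof.* For the product, split a product of two simplices according to the relative order of the variables. The second claim follows from the definition. ∎

### 3.2 Intervals around rational numbers

A *label* is a pair of integers $(p,q)$ with $0<p/q<1$. Its *cell* is the open interval $I$ with centre $p/q$ and radius $\ell=1/(K|q|^3)$. The closure of $I$ lies in $(0,1)$. Each cell has two labels, $(p,q)$ and $(-p,-q)$. Its *height* is $|q|$, and its *mass* is
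$$m(I)=4^{-k}\ell^{2k+1}\int_{-1}^1(1-s^2)^{2k}\,ds .$$

**Lemma 3.2 (Overlaps).** *Let $I\ne I'$ be cells of heights $q\le q'$ and radii $\ell,\ell'$, whose closures meet. Then:*

1. *$q<q'$, and either the cells are concentric or $q'\ge2q$;*
2. *the centre of $I'$ lies in the closure of $I$;*
3. *some point is at distance at least $\ell'/2$ from the complements of both cells.*

*Proof.* This is clear for concentric cells. Otherwise the centres are at distance at least $1/(qq')$ and at most $2/(Kq^3)$, so $q'\ge 2q^2$.

The endpoints of $I$ are integer multiples of $1/(Kq^3)$. Hence the centre of $I'$ is either one of them, or at distance at least $1/(Kq^3q')>\ell'$ from both. In the first case half of $I'$ lies in $I$. In the second case $I'\subset I$. ∎

### 3.3 A Cantor set

Go through the cells by increasing height, and keep a cell when it is disjoint from all those kept before. Call the kept cells *gaps*, and let $\mathcal G$ be their family. Put
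$$Z=[0,1]\setminus\bigcup_{I\in\mathcal G}I,\qquad m^*=\sum_{I\in\mathcal G}m(I).$$

**Lemma 3.3 (The gaps form the heaviest packing).** *The set $Z$ is a Cantor set of measure greater than $1-2/K$. Every family $\mathcal P$ of pairwise disjoint cells satisfies*
$$\sum_{I\in\mathcal P}m(I)\le m^*-\frac12\sum_{I\in\mathcal G\setminus\mathcal P}m(I).$$

*Proof.* The cells have total length at most $\sum_{q\ge2}2/(Kq^2)<2/K$. By Lemma 3.2(2), every rational in $(0,1)$ lies in the closure of a gap, so $Z$ is nowhere dense. By Lemma 3.2(3), the gaps have disjoint closures, so $Z$ has no isolated point.

The label of a gap $I$ is a reduced fraction. Otherwise, the concentric cell with reduced label was examined earlier. Its centre then lies in the closure of a gap of smaller height than $I$, and $I$ would have been rejected.

By Lemma 3.2(1), a cell of greater height that meets a gap $I$ of radius $\ell$ therefore has radius at most $\ell/8$. If such cells are pairwise disjoint, their radii sum to at most $2\ell$. Their masses then sum to at most $2\cdot8^{-2k}m(I)\le m(I)/2$.

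Each cell of $\mathcal P\setminus\mathcal G$ meets a gap of smaller height, and this gap is not in $\mathcal P$. The inequality follows. ∎

## 4 Encoding an Integrality Test in a Curve

### 4.1 The program

On the cell $I$ of a label $(p,q)$, define
$$s=Kq^2(qt-p),\qquad r=\frac{1-s^2}{2Kq^3},\qquad y=\frac1q,\qquad \rho=\frac1r .$$
For $n\in\{p,q\}$ and $j\in\{0,\frac12\}$, define
$$E_n=e^{4\pi i ns},\qquad W_{n,j}=\frac{E_n-1}{s-j}.$$

The variable $s$ is a contracted clock, which crosses $(-1,1)$ as $t$ crosses $I$. The oscillators $E_n$ perform the test: for real parameters $p$ and $q$, the quotients $W_{n,j}$ have no pole exactly when both parameters are integers.

We have $\frac12\operatorname{dist}(t,\partial I)\le|r|\le\operatorname{dist}(t,\partial I)$ and $\int_Ir^{2k}dt=m(I)$. For every polynomial $F$,
$$\frac{d}{dt}\big(r^mF(s)\big)=r^{m-1}\Big(-msF(s)+\tfrac12(1-s^2)F'(s)\Big).\tag{1}$$
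So there is a polynomial $R$ of degree at most $k$, the same for all labels, such that
$$(r^{2k})^{(k)}=r^kR(s).\tag{2}$$
It is nonzero, since $r^{2k}$ has degree $4k$ in $t$.

### 4.2 Shrinking the program

Let $\mathcal M$ be the set of formal monomials in $p,q,y,\rho,s$ of degree at most $N$ in $(p,q,y,\rho)$ and at most $k$ in $s$. We use a real coordinate $z_\mu$ for each $\mu\in\mathcal M$, and complex coordinates $f_n$ and $w_{n,j}$. Together they form a vector $x\in\mathbb R^d$, where $d$ depends only on $N$. We write $u=z_1$. We write $z_R$ for the linear combination of the $z_{s^i}$ with the coefficients of $R$.

**Definition 4.1 (Arcs).** The *arc* of a label is the function on its cell given by
$$z_\mu=r^k\mu,\qquad f_n=r^kE_n,\qquad w_{n,j}=r^kW_{n,j}.$$
A *reference solution* $x^*:[0,1]\to\mathbb R^d$ vanishes on $Z$ and equals one of the two arcs on each gap.

As $k$ is even, all reference solutions have the same coordinate $u^*=r^k$.

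For a Lipschitz function $x:[0,1]\to\mathbb R^d$, let $a$ be the solution of $a^{(k)}=z_R$ with zero initial data. Consider the following equations.

- **(P1)** $u\,z_{\mu v}=z_\mu z_v$, for $v\in\{p,q,y,\rho,s\}$ and $\mu v\in\mathcal M$. ▶ *the ratios $z_\mu/u$ are monomials*
- **(P2)** $z_{qy}=u$, $\;z_s=K(t\,z_{q^3}-z_{pq^2})$, $\;z_\rho-z_{\rho s^2}=2Kz_{q^3}$. ▶ *algebraic relations*
- **(P3)** $uz_p'=z_pu'$, $\;uz_q'=z_qu'$, $\;uz_s'-z_su'=Kuz_{q^3}$, $\;u'=-kz_{\rho s}$. ▶ *inputs, clock and envelope*
- **(P4)** $uf_n'-f_nu'=4\pi iKz_{nq^3}f_n$, $\;|f_n|^2=u^2$. ▶ *oscillators*
- **(P5)** $u(f_n-u)=(z_s-ju)\,w_{n,j}$. ▶ *integrality test*
- **(P6)** $a=u^2$. ▶ *amplitude*

Let $P(t,x,x',a)$ be the real vector of the differences between left and right sides. It is a polynomial map, and $P(t,0,0,0)=0$.

**Remark 4.2 (Why fix the amplitude in this way).** Equations (P1)–(P5) are homogeneous in $x$, so they hold for every multiple of an arc. One could exclude these multiples with an algebraic form of $u\rho^k=1$, but violations by small arcs would then be too faint to detect. Equation (P6) compares a linear expression with a quadratic one, and keeps the whole system of degree two in $x$.

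**Lemma 4.3 (Reference solutions).** *Every reference solution is $C^4$. Its derivatives of order at most $4$ vanish on $Z$, and on the gaps*
$$|x^{*(i)}|\le C|r|^{k-N-2i}\qquad(0\le i\le4).\tag{3}$$
*It satisfies $P=0$ and $\int_0^1u^{*2}dt=m^*$.*

*Proof.* The quantities $|p|,|q|,|y|,|\rho|$ and $K|q|^3$ are at most $1/|r|$. So (1) gives (3) for the $z_\mu$. Since
$$W_{n,j}=4\pi in\int_0^1e^{4\pi in(j+\theta(s-j))}d\theta,$$
the $i$-th derivatives of $E_n$ and $W_{n,j}$ are $O(|r|^{-1-2i})$. This gives (3) for the other coordinates.

Suppose that a function vanishes on $Z$, and that its derivatives of order at most $m$ on the gaps are $O(\operatorname{dist}(t,Z)^2)$. By induction on $m$, it is $C^m$ and these derivatives vanish on $Z$. This applies to $x^*$ with $m=4$, and to $u^{*2}$ with $m=k$. By (2), we get $a=u^{*2}$. The other equations follow by substitution. ∎

### 4.3 Robustness

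**Definition 4.4 (Approximate solutions).** A Lipschitz function $x:[0,1]\to\mathbb R^d$ is a *$(\delta,H)$-solution* if:

- $x(0)=0$, $|x(1)|\le\delta$, and $|x'|\le H$ almost everywhere; ▶ *boundary values and speed*
- $\|P(t,x,x',a)\|_{L^2(0,1)}\le\delta$; ▶ *the equations nearly hold*
- $\int_0^1u^2dt\ge m^*-\delta$. ▶ *the mass is nearly maximal*

The next theorem says that such a function must perform all the computations, apart from very small ones.

**Theorem 4.5 (The program is robust).** *If $N$ is large enough, then for all $K$ and $H$ there are $C,\delta_0>0$ with the following property. Let $x$ be a $(\delta,H)$-solution with $0<\delta<\delta_0$. Then there are a reference solution $x^*$ and a smooth function $\chi:[0,1]\to[0,1]$, compactly supported in the union of the gaps, such that $|\chi'|\le C/|r|$, $|\chi''|\le C/r^2$, and*
$$\int_{\{\chi<1\}}|x^{*\prime\prime}|^2dt+\int_{\operatorname{supp}\chi}|r|^{k-N-8}\,|x-x^*|\,dt\le C\delta^{2/3}.\tag{4}$$

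Section 6 contains the proof. The exponent $2/3$ is the one we need: we shall see that a detour of length $Y$ can hide a residual only of order $Y^{3/2}$.

## 5 A Shortest Curve with a Cantor Set of Singularities

### 5.1 Main statement

Fix $N$ as in Theorem 4.5, and put $D=d+1$ and $S=2k+5$. For $0<\lambda\le1$, a reference solution defines the curve $t\mapsto(t,\lambda x^{*\prime}(t))$ in $\mathbb R^D$. Its length is
$$L(x^*)=\int_0^1\sqrt{1+\lambda^2|x^{*\prime\prime}|^2}\,dt .$$
On each gap, choose the arc that contributes less to this integral. Let $\Gamma$ be the resulting curve and $L^*$ its length. Then $L^*\le L(x^*)$ for all reference solutions, and $L^*\le1+C\lambda^2$ by (3).

**Theorem 5.1 (Minimality).** *Let $\lambda$ be small enough, depending on $K$. Let $\gamma=(t,\lambda h):[0,L]\to\mathbb R^D$ have unit speed, start at $0$, and have the same iterated integrals of order at most $S$ as $\Gamma$. Then $L\ge L^*$. If $L=L^*$, then $\dot t\ge\frac12$ almost everywhere, and the $u$-coordinate of $h$ equals $u^{*\prime}(t)$.*

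To prove it, we assume $L\le L^*$. In this section, constants do not depend on $\lambda$ or $\gamma$.

### 5.2 From a competitor to an approximate solution

Write $dt=\dot t\,d\sigma$, and integrate from $\sigma=0$. Along $\gamma$, define
$$x=\int h\,dt,\qquad a_{k-1}=\int z_R\,dt,\qquad a_i=\int a_{i+1}\,dt\quad(0\le i<k-1),$$
and put $P=P(t,x,h,a_0)$. By Lemma 3.1, $x$ has order at most $2$, $a_0$ has order at most $k+2$, and $\int|P|^2dt$ has order at most $S$. So the following values are the same as for $\Gamma$:
$$t(L)=1,\quad h(L)=x(L)=0,\quad\int_0^Lu^2dt=m^*,\quad\int_0^L|P|^2dt=0.\tag{5}$$
The last equation does not yet give $P=0$, because $\dot t$ may be negative.

A curve from $(0,0)$ to $(1,0)$ through $(t,\lambda h)$ has length at least $\sqrt{1+4\lambda^2|h|^2}$. Hence $|h|\le H$ for a constant $H$. It follows that $t,h,x$ and the $a_i$ are bounded. Any fixed polynomial in them is $O(1/\lambda)$-Lipschitz in $\sigma$.

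Let $Y$ be the measure of $\{\sigma:\dot t<\frac12\}$. Since $1=\int\dot t\,d\sigma\le L-Y/2$, we have $Y=O(\lambda^2)$. Write $\dot t^\pm$ for the positive and negative parts of $\dot t$.

**Lemma 5.2 (Small residual).** $\int_0^L|P|^2\dot t^+d\sigma=O(Y^3/\lambda^2)$.

*Proof.* Let $\Pi=\max|P|$, and assume $\Pi>0$. By (5),
$$\int|P|^2\dot t^+d\sigma=\int|P|^2\dot t^-d\sigma\le Y\Pi^2 .$$
The function $P$ vanishes at $\sigma=0$ and is $O(1/\lambda)$-Lipschitz. So $|P|\ge\Pi/2$ on an interval of length $b\ge\lambda\Pi/C$. The left side is then at least $\Pi^2(b-Y)/8$. Hence $b\le9Y$ and $\Pi=O(Y/\lambda)$. ∎

For $\theta\in[0,1]$, let $\sigma_\theta$ be the first time at which $t=\theta$.

**Lemma 5.3 (Removing loops).** *If $F$ is a $\Lambda$-Lipschitz function of $\sigma$, then*
$$\int_0^{\sigma_\theta}F\,dt=\int_0^\theta F(\sigma_{\theta'})\,d\theta'+O(\Lambda Y^2).$$
*The same holds with upper limits $L$ and $1$. If $F\ge0$, then $\int_0^1F(\sigma_\theta)\,d\theta\le\int_0^LF\dot t^+d\sigma$.*

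*Proof.* Let $T(\sigma)=\min(1,\max_{[0,\sigma]}t)$. By change of variables, the integrals in $\theta$ are the integrals of $F\,dT$.

The open set $\{t\ne T\}$ contains neither $0$, nor $L$, nor any $\sigma_\theta$. Outside it, $\dot t=\dot T$ almost everywhere. On each of its components $B$, the function $T$ is constant and $\int_B dt=0$. In particular $\dot T\le\dot t^+$, which gives the last claim.

If $Y_B$ is the measure of $B\cap\{\dot t<\frac12\}$, then $0\ge\frac12(|B|-Y_B)-Y_B$. So $\sum_B|B|\le3Y$. Subtracting a constant from $F$ on $B$ gives $|\int_BF\,dt|\le\Lambda|B|^2$, and we sum over $B$. ∎

Define $\hat h(\theta)=h(\sigma_\theta)$ and $\hat x(\theta)=\int_0^\theta\hat h$. Let $\hat a$ be the function associated with $\hat x$ in Section 4.2.

**Lemma 5.4 (Competitors are approximate solutions).** *There is a constant $C_1$ such that $\hat x$ is a $(\delta,H)$-solution for every $\delta>\delta_Y:=C_1Y^{3/2}/\lambda$.*

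*Proof.* Lemma 5.3 gives $\hat x(\theta)=x(\sigma_\theta)+O(Y^2/\lambda)$. Applied $k$ more times, it gives $\hat a(\theta)=a_0(\sigma_\theta)+O(Y^2/\lambda)$. With (5), it also gives
$$\hat x(1)=O(Y^2/\lambda),\qquad\int_0^1\hat u^2=m^*+O(Y^2/\lambda).$$
So the residual of $\hat x$ differs from $P(\sigma_\theta)$ by $O(Y^2/\lambda)$. By Lemmas 5.2 and 5.3, the function $\theta\mapsto P(\sigma_\theta)$ has $L^2$ norm $O(Y^{3/2}/\lambda)$. ∎

### 5.3 Proof of Theorem 5.1

Since $\delta_Y=O(\lambda^2)$, we have $\delta_Y<\delta_0$ for small $\lambda$. Take $\delta\in(\delta_Y,\delta_0)$, and apply Theorem 4.5 to $\hat x$ to obtain $x^*$ and $\chi$. Put
$$v=x^{*\prime\prime},\qquad\varphi=\frac{\chi\,v}{\sqrt{1+\lambda^2|v|^2}},$$
and extend $\varphi$ by zero to $\mathbb R$. By (3), the functions $\varphi,\varphi',\varphi''$ are $O(|r|^{k-N-8})$, and in particular bounded.

The vector $\big(\sqrt{1-\lambda^2|\varphi(t)|^2},\,\lambda\varphi(t)\big)$ has norm one. Its scalar product with $\dot\gamma$ is at most $1$. For small $\lambda$, this product is at most $3/4$ wherever $\dot t<\frac12$. Therefore
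$$L\ge\frac Y4+\int_0^1\sqrt{1-\lambda^2|\varphi|^2}\,d\theta+\lambda^2\int_0^L\varphi(t)\cdot dh .$$
Integrating by parts twice, with Lemma 5.3 in between, we get
$$\int_0^L\varphi(t)\cdot dh=-\int_0^L\varphi'(t)\cdot h\,dt=\int_0^1\varphi''\cdot\hat x\,d\theta+O(Y^2/\lambda).$$
Moreover,
$$\int_0^1\varphi''\cdot\hat x=\int_0^1\varphi\cdot v+\int_0^1\varphi''\cdot(\hat x-x^*),$$
and the last term is $O(\delta^{2/3})$ by (4).

Where $\chi=1$, we have
$$\sqrt{1-\lambda^2|\varphi|^2}+\lambda^2\varphi\cdot v=\sqrt{1+\lambda^2|v|^2}.$$
Elsewhere the left side is at least the right side minus $2\lambda^2|v|^2$. Using (4) again,
$$L\ge L(x^*)+\frac Y4-C\lambda^2\delta^{2/3}-C\lambda Y^2 .$$
Replace $L(x^*)$ by $L^*$, and let $\delta$ decrease to $\delta_Y$. For small $\lambda$ this gives
$$L\ge L^*+Y\Big(\frac14-C\lambda^{4/3}-C\lambda\Big)\ge L^*+\frac Y8 .$$

Thus $L=L^*$ and $Y=0$, so (4) holds for arbitrarily small $\delta$. It follows that
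$$\min\big(|u^{*\prime\prime}|^2,\ |r|^{k-N-8}|\hat u-u^*|\big)$$
has integral zero over the gaps. Since $u^{*\prime\prime}\ne0$ almost everywhere on the gaps, $\hat u=u^*$ there. The gaps are dense, so $\hat u=u^*$ on $[0,1]$. Differentiating gives the last claim. ∎

### 5.4 Proof of Theorem 2.2

By Theorem 5.1, the arc-length parametrization of $\Gamma$ is $S$-shortest. It is $C^2$ by Lemma 4.3, and it is analytic over the gaps.

The function $u^*$ is not $C^k$ on any relatively open interval that meets $Z$. Indeed, it vanishes on the perfect set $Z$, so by Rolle's theorem its $k$-th derivative would vanish at the points of $Z$ in that interval. But the interval contains an endpoint of a gap, where the $k$-th derivative from inside the gap tends to $k!$.

Let $\gamma$ be any $S$-shortest curve with the same iterated integrals as $\Gamma$. Since $\dot t\ge\frac12$, smoothness of $\gamma$ near a time $\sigma$ implies smoothness of $u^*$ near $t(\sigma)$. So the singular set of $\gamma$ contains $\{\sigma:t(\sigma)\in Z\}$. For $\Gamma$ it equals this set, which is a Cantor set.

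As $\dot t\le1$, this set has measure at least $|Z|>1-2/K$, whereas $L^*\le1+C\lambda^2$. Choose $K$ large, and then $\lambda$ small. Neither $D$ nor $S$ depends on these choices. ∎

## 6 Missing Proofs

It remains to prove Theorem 4.5.

### 6.1 Conventions

Fix a $(\delta,H)$-solution $x$, and note that $|x|\le H$. Constants $C$ may depend on $N,K,H$. The number $\delta$ is assumed small in terms of these.

We write $A\lesssim B$ for $|A|\le CB$. We write $A\prec B$, or $A=\tilde O(B)$, for
$$|A|\le C\delta^{-c/N}B,$$
where $c$ is an absolute constant. We write $A\succ1$ when $A>0$ and $1/A\prec1$.

Only finitely many exponents $c$ occur below, and none depends on $N$. We take $N$ so large that $c/N<0.01$ for all of them. Then any quantity $\prec\delta^{0.04}$ is negligible compared with any quantity $\succ1$.

Put $\tau=\delta^{0.36}$. An *excursion* is a component $J$ of $\{|u|>\tau\}$ on which $U=\max_J|u|$ is at least $\delta^{0.35}$. By the boundary conditions, $|u|=\tau$ at both ends of $J$.

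### 6.2 Each excursion follows an arc

**Lemma 6.1 (One excursion).** *Every excursion $J$ has length $|J|\succ1$. There is a label, with cell $I$, arc $x^\circ$ and envelope $u^\circ=r^k$, such that:*

1. *$\{u^\circ\ge2\tau\}\subset J\subset I$, and $\max u^\circ\ge\delta^{0.35}/2$;*
2. *$\int_Ju^2\le m(I)+\tilde O(\delta^{0.8})$;*
3. *$\int_Ju^\circ|x-x^\circ|\prec\delta^{0.72}$.*

*Proof.* On $J$, let $p,q,y,\rho,s$ denote the ratios $z_p/u,\dots,z_s/u$, and let $E_n=f_n/u$. Put $\varepsilon=|P|/u^2$. Then $\|\varepsilon\|_{L^2(J)}\le\delta^{0.28}$.

**Step 1: the ratios are not large.** Let $v$ be one of the five real ratios, and put $\zeta_i=z_{v^i}/u$. At a point where $\varepsilon\le1$, (P1) gives $|\zeta_{i+1}-v\zeta_i|\le1$. If $|v|\ge2$, induction yields
$$(|v|/2)^N\le|\zeta_N|\le H/\tau .$$
So $v\prec1$ at such a point.

The other points of $J$ have measure at most $\delta^{0.56}$, whereas $|J|\ge\tau/H$. Also, $\log(1+|v|)$ is $(H/\tau)$-Lipschitz. Hence $v\prec1$ throughout $J$.

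**Step 2: inputs and clock.** By (P1) and Step 1, $z_\mu/u=\mu+\tilde O(\varepsilon)$ for monomials of degree at most $4$. So (P2) and (P3) give the following equations, each with an error $\tilde O(\varepsilon)$:
$$\begin{gathered}qy=1,\qquad s=Kq^2(qt-p),\qquad\rho(1-s^2)=2Kq^3,\\ p'=q'=0,\qquad s'=Kq^3,\qquad u'/u=-k\rho s.\end{gathered}\tag{6}$$

Choose $t_1\in J$ with $|u(t_1)|=U$. Put $\eta_0=\delta/U^2$, and let $\eta(t)$ be $\delta$ divided by the minimum of $u^2$ between $t_1$ and $t$. The $L^1$ and $L^2$ norms of $\varepsilon$ between these points are at most $\eta(t)$. Moreover $\eta_0\le\eta\le\delta^{0.28}$.

Let $J_0$ be the component of $\{|u|\ge U/2\}$ containing $t_1$. On $J_0$, the function $\log|u|$ varies by $\log2$, while $u'/u\prec1+\varepsilon$. Hence $|J|\ge|J_0|\succ1$. So there is $t_2\in J_0$ at which (6) holds with $\varepsilon(t_2)\prec\eta_0$.

Put $\bar p=p(t_1)$, $\bar q=q(t_1)$, $\nu=K\bar q^3$ and $\bar s=K\bar q^2(\bar qt-\bar p)$. Integrating the differential equations in (6), and evaluating the first two equations at $t_2$, gives
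$$p=\bar p+\tilde O(\eta),\qquad q=\bar q+\tilde O(\eta),\qquad s=\bar s+\tilde O(\eta),\qquad|\bar q|\succ1.\tag{7}$$

**Step 3: the envelope.** Where $\varepsilon\le\delta^{0.1}$, the third equation of (6) shows that $|1-\bar s^2|\succ1$. The other points have measure at most $\delta^{0.36}$, and $(\bar s^2)'\prec1$. So $|1-\bar s^2|\succ1$ on all of $J$.

It follows that $\rho=2\nu/(1-\bar s^2)+\tilde O(\varepsilon+\eta)$. Integrating the last equation of (6),
$$u=A\,|1-\bar s^2|^k\,\big(1+\tilde O(\eta)\big),\qquad A=\frac{u(t_1)}{|1-\bar s(t_1)^2|^k}.\tag{8}$$

At both ends of $J$ we have $|u|\le\delta^{0.01}U$. Thus $|1-\bar s^2|$ is not monotone on $J$, which forces $|\bar s|<1$ there. At the two ends, $\bar s$ is close to $-1$ and to $1$, in some order. So $J$ contains the *core*
$$J_c=\{|\bar s|\le3/4\}.$$

From (8) we get $U\le|A|\le2U$, and $|u|\gtrsim U$ on the core. The minimum of $1-\bar s^2$ on an interval is attained at an endpoint, so (8) also gives
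$$\eta(t)\lesssim\delta/u(t)^2.\tag{9}$$
In particular, $\eta\lesssim\eta_0$ and $\|\varepsilon\|_{L^2}\lesssim\eta_0$ on the core.

**Step 4: the inputs are nearly integers.** By (P4),
$$E_n'=4\pi iK\,(z_{nq^3}/u)\,E_n+O(\varepsilon).$$
The coefficient of $E_n$ is purely imaginary. Together with $|E_n(t_2)|^2=1+O(\varepsilon(t_2))$, this gives $|E_n|\le2$. Integrating with the help of (7),
$$E_n=\bar E_n+\tilde O(\eta),\qquad\bar E_n(t)=E_n(t_1)\,e^{4\pi i\bar n(\bar s(t)-\bar s(t_1))}.$$

Fix $n$ and $j$, write $w=w_{n,j}$, and define $t_0$ by $\bar s(t_0)=j$. Let
$$G=A(1-\bar s^2)^k(\bar E_n-1).$$
On the core we have $G',G''\prec U$, and (P5) gives
$$(s-j)\,w=G+\tilde O\big(U(\varepsilon+\eta_0)\big).$$

Put
$$\beta=(\delta/U)^{2/5},\qquad\omega_0=\beta^2/U=\delta^{0.8}U^{-1.8}.$$
Since $U\ge\delta^{0.35}$, we have
$$U\eta_0=\beta^{5/2},\qquad\beta\le\delta^{0.26},\qquad\eta_0/\beta\le\delta^{0.04},\qquad\eta_0\le\omega_0\le\delta^{0.17}.$$

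Choose points $t_\pm$ with $\pm(t_\pm-t_0)\in[\beta,2\beta]$ and $\varepsilon(t_\pm)\lesssim\eta_0\beta^{-1/2}$. They lie in the core. By (7),
$$g_\pm:=s(t_\pm)-j=\nu\,(t_\pm-t_0)\big(1+\tilde O(\eta_0/\beta)\big).$$
Expanding $G$ at $t_0$ yields
$$w(t_\pm)=\frac{G(t_0)}{g_\pm}+\frac{G'(t_0)}\nu+\tilde O(\beta).$$
The numbers $g_\pm$ have opposite signs and are $\prec\beta$. Also $|w(t_+)-w(t_-)|\le4H\beta$. Subtracting the two expansions gives $G(t_0)\prec\beta^2$, that is,
$$\bar E_n(t_0)=1+\tilde O(\omega_0).$$

Comparing $j=0$ with $j=\frac12$, we get $e^{2\pi i\bar n}=1+\tilde O(\omega_0)$. So $\bar p$ and $\bar q$ are within $\tilde O(\omega_0)$ of integers $p^\circ$ and $q^\circ$, and $q^\circ\neq0$ by (7). The core lies in $(0,1)$, has centre $\bar p/\bar q$, and has length $\succ1$. Hence it contains $p^\circ/q^\circ$, and $(p^\circ,q^\circ)$ is a label.

Let $I$ be its cell and $\ell$ the radius of $I$. Mark the variables of this label with $\circ$, and let $r$ be its function from Section 4.1. Since $s^\circ=\bar s+\tilde O(\omega_0)$, we have $1-s^{\circ2}\succ1$ on $J$. Thus $J\subset I$. With $\omega=\omega_0+\eta$, we obtain on $J$
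$$|p-p^\circ|+|q-q^\circ|+|s-s^\circ|+|E_n-E_n^\circ|\prec\omega,\qquad u=Bu^\circ\big(1+\tilde O(\omega)\big),\tag{10}$$
where $B=A(2/\ell)^k$.

**Step 5: the amplitude.** On the core, $|s|\le1$. So (P1) gives $z_{s^i}=us^i+O(U\varepsilon)$ for all $i\le k$. By (10) and (P6), on the core,
$$z_R=Bu^\circ R(s^\circ)+\tilde O\big(U(\varepsilon+\omega_0)\big),\qquad a=B^2u^{\circ2}+\tilde O\big(U^2(\varepsilon+\omega_0)\big).$$

Fix a smooth function $\Psi$, supported in $(-\frac12,\frac12)$, with $\int(1-s^2)^kR(s)\Psi(s)\,ds\ne0$. Put $\psi=\Psi(s^\circ)$. Then $\psi$ is supported in the core, and $\psi^{(k)}\lesssim\ell^{-k}$. Since $k$ is even, (2) gives
$$M:=\int u^\circ R(s^\circ)\,\psi=\int u^{\circ2}\psi^{(k)},\qquad|M|\gtrsim\ell^{k+1}.$$

Insert the two estimates above into the identity $\int a\psi^{(k)}=\int z_R\psi$. Using $U\lesssim|B|\ell^k$, we find
$$|B^2-B|\,\ell^{k+1}\prec\omega_0\,(B^2+|B|)\,\ell^k.$$
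As $1/\ell\prec1$ and $B\ne0$, this reads $|B-1|\prec\omega_0(|B|+1)$. Therefore $B=1+\tilde O(\omega_0)$, and
$$u=u^\circ\big(1+\tilde O(\omega)\big)\quad\text{on }J.\tag{11}$$

At the ends of $J$ we have $u^\circ<2\tau$, and $u^\circ$ decreases away from the centre of $I$. This proves item 1.

By (9), and since $U^2\omega_0\lesssim\delta^{0.8}$,
$$\int_Ju^{\circ2}(\varepsilon+\omega)\lesssim\delta^{0.8}.\tag{12}$$
With (11), this proves item 2.

**Step 6: the coordinates $z_\mu$ and $f_n$.** On $J$ we have $r^k\ge\tau/2$. Since $k=N^2$, this gives $|r|^{-N}\prec1$.

Consider a point where $\varepsilon\le\delta^{0.1}$. By (6) and (10),
$$|y-y^\circ|+|\rho-\rho^\circ|\prec\varepsilon+\omega .$$
So $p,q,y,\rho\lesssim1/|r|$ and $|s|\le2$ at this point. Every monomial of $\mathcal M$ is therefore $\prec1$, including those of high degree. Induction along (P1) gives $z_\mu/u=\mu+\tilde O(\varepsilon)$ for all $\mu\in\mathcal M$. Hence
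$$|z_\mu-z_\mu^\circ|+|f_n-f_n^\circ|\prec u^\circ(\varepsilon+\omega).$$
By (12), these points contribute $\tilde O(\delta^{0.8})$ to item 3.

At the other points we use only $|x-x^\circ|\lesssim1$. They contribute at most
$$C\delta^{-0.2}\int_J|u|\,\varepsilon^2\le C\delta^{-0.2}\,\delta^2\,\tau^{-3}=C\delta^{0.72}.$$

**Step 7: the coordinates $w_{n,j}$.** Use the notation of Step 4. Subtract (P5) for $x^\circ$ from (P5) for $x$, after dividing by $u^\circ$ and $u$ respectively. Since $w^\circ\prec u^\circ$, (10) and (11) give
$$|s-j|\,|w-w^\circ|\prec u^\circ(\varepsilon+\omega).$$

Outside the core, $|s-j|\ge1/8$, and (12) applies.

On the core, if $|t-t_0|\ge\beta$, then $|s-j|\ge|\nu||t-t_0|/2$. By the Cauchy–Schwarz inequality, the integral of $|w-w^\circ|$ over this part is
$$\prec U\big(\eta_0\beta^{-1/2}+\omega_0\log(1/\beta)\big)\prec\beta^2.$$

The same pointwise bound gives $|w-w^\circ|(t_+)\prec\beta$. The function $w-w^\circ$ is $C$-Lipschitz, so its integral over $|t-t_0|\le\beta$ is also $\prec\beta^2$.

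The core thus contributes $\tilde O(U\beta^2)=\tilde O(\delta^{0.8})$. This completes item 3. ∎

### 6.3 Proof of Theorem 4.5

The excursions are disjoint and have length $\succ1$, so their number is $\prec1$. Let $\mathcal P$ be the family of cells assigned to them by Lemma 6.1.

Distinct excursions have disjoint cells. Suppose otherwise, and let $\ell'$ be the smaller of the two radii. By Lemma 3.2(3), or trivially if the cells coincide, there is a point at which both envelopes are at least $(\ell'/4)^k$. By Lemma 6.1(1),
$$(\ell'/4)^k\ge2^{-k-1}\delta^{0.35}\ge2\tau,$$
so this point lies in both excursions. This is a contradiction.

Outside the excursions, $|u|\le\delta^{0.35}$. By Lemma 6.1(2),
$$m^*-\delta\le\int_0^1u^2\le\delta^{0.7}+\sum_{I\in\mathcal P}m(I)+\tilde O(\delta^{0.8}).$$
Lemma 3.3 now gives
$$\sum_{I\in\mathcal G\setminus\mathcal P}m(I)\prec\delta^{0.7}.\tag{13}$$

Define $x^*$ by taking the arc given by Lemma 6.1 on each cell of $\mathcal G\cap\mathcal P$, and either arc on the other gaps. Fix a smooth function $\chi_0:\mathbb R\to[0,1]$ that equals $0$ on $(-\infty,2]$ and $1$ on $[3,\infty)$. Put $\chi=\chi_0(u^*/\tau)$ on the cells of $\mathcal G\cap\mathcal P$, and $\chi=0$ elsewhere. The required bounds on $\chi'$ and $\chi''$ follow from (1).

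By (13),
$$\int_{\{\chi<1\}}u^{*2}\le9\tau^2+\sum_{I\in\mathcal G\setminus\mathcal P}m(I)\prec\delta^{0.7}.$$
By (3), $|x^{*\prime\prime}|^2\lesssim(u^{*2})^{1-(N+4)/k}$, and $(N+4)/k\le2/N$. Hölder's inequality shows that the first integral in (4) is $\prec\delta^{0.7}$.

The support of $\chi$ lies in the excursions, and $u^*\ge2\tau$ on it. So $|r|^{k-N-8}\prec u^*$ there. By Lemma 6.1(3), the second integral in (4) is $\prec\delta^{0.72}$.

The sum is at most $C\delta^{0.69}\le C\delta^{2/3}$. ∎

## Appendix: Notations

| Concept | Notation | Comment |
|---|---|---|
| Degrees | $N$, $k=N^2$ | Absolute constants |
| Sparseness of the cells | $K$ | Chosen according to $\alpha$ |
| Transverse scale | $\lambda$ | Chosen last |
| Gaps, Cantor set, total mass | $\mathcal G$, $Z$, $m^*$ | Section 3.3 |
| Clock and local scale | $s$, $r$ | Section 4.1 |
| Reference solution, envelope | $x^*$, $u^*=r^k$ | Definition 4.1 |
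| Residual | $P$ | Equations (P1)–(P6) |
| Length of the detours | $Y$ | Measure of $\{\dot t<\frac12\}$ |
| Bound up to $\delta^{-c/N}$ | $\prec$, $\tilde O$ | Section 6.1 |
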